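\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Rot}{\mathcal{R}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\ham}{\mathsf{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Exponential growth with one unstable geodesic]{Exponential resolvent growth with a single unstable geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$ we construct a compactly supported perturbation of the Euclidean metric on $\RR^n$ which traps exactly one geodesic. This geodesic is unstable, and nearby geodesics escape at a polynomial rate. Nevertheless the cutoff resolvent grows exponentially, resonances approach the real axis exponentially fast, and local energy decays only logarithmically. Thus Burq's universal bounds can be attained without stable trapping. We also give examples for damped waves and in three dimensions.
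\end{abstract}

\maketitle

\section{Introduction}

The high frequency behaviour of waves is closely tied to the geodesics which fail to escape to infinity. Let $g$ be a smooth metric on $\RR^n$, Euclidean outside a compact set, and let
\[
R(\lambda)=(-\Delta_g-\lambda^2)^{-1}
\]
be the outgoing resolvent, continued from $\operatorname{Im}\lambda>0$. The \emph{trapped set} $K$ consists of the unit vectors whose geodesics stay in a compact set for all $t\in\RR$. If $K$ is empty, then $\|\chi R(\lambda)\chi\|=O(\lambda^{-1})$ as $\lambda\to+\infty$, for any $\chi\in C_c^\infty(\RR^n)$. With no assumption on $K$, the work of Burq \cite{Bu98} (see also Cardoso--Vodev \cite{CV}) gives
\begin{equation}\label{E:burq}
\|\chi R(\lambda)\chi\|_{L^2\to L^2}\leq e^{C\lambda},\qquad \lambda\gg1.
\end{equation}
It also gives an exponentially thin resonance free region and logarithmic decay of local energy.

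The known examples which saturate \eqref{E:burq} have stable trapping. They include the spherically symmetric media of Ralston \cite{Ra} and obstacles with an elliptical cavity \cite{BCGLL}, where a set of rays of positive measure is trapped. For analytic elliptic periodic rays, Cardoso--Popov \cite{CP} constructed quasimodes giving growth like $\exp(c\lambda^q)$ with $q<1$.

For unstable trapping the known results look very different. A hyperbolic closed geodesic costs only a factor $\log\lambda$ over the non-trapping estimate, as do thin hyperbolic sets and normally hyperbolic manifolds \cite{Ik,Bu04,Ch07,NZ,WZ}. By Bony--Burq--Ramond \cite{BBR} this is the least possible loss. If the instability is degenerate the loss can be a power of $\lambda$; see \cite[\S2.2]{Wu} for an account of the first examples. Christianson \cite{Ch13} treated warped products, under a regularity assumption and with finitely many trapped components. He proved that the cutoff resolvent is $O(\lambda^\ep)$ whenever all the trapping is at least weakly unstable, and $O(\lambda^{-\delta})$ if in addition the metric is analytic. Polynomial bounds also hold for a class of obstacles with parabolic trapping \cite{CSGS}.

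These results lead to a basic question which, as far as we know, has remained open. \emph{Does instability of the trapped set force a polynomial resolvent bound, or at least some improvement of \eqref{E:burq}?} In this paper we show that it does not, even if the trapped set is a single closed geodesic, the metric is analytic near it, and the instability is of finite order.

\begin{theorem}[Exponential growth]\label{T:main}
Let $n\geq4$ and $\lambda_k=\sqrt{k(k+n-1)}$. There are a smooth metric $g$ on $\RR^n$, Euclidean outside a compact set, and a simple closed geodesic $\gamma$, near which $g$ is real analytic, with the following properties.
\begin{enumerate}
\item[(i)] The trapped set $K$ consists of the unit tangent vectors of $\gamma$. Moreover, there is $\kappa>0$ such that, if the geodesic with initial unit vector $\rho$ stays in a ball $B$ for $|t|\leq T$, then
\begin{equation}\label{E:escape}
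\dist(\rho,K)\leq C_BT^{-\kappa}.
\end{equation}
\item[(ii)] If $\chi\in C_c^\infty(\RR^n)$ equals $1$ near $\gamma$, there is $c>0$ such that, for all large $k$,
\[
\|\chi R(\lambda_k)\chi\|_{L^2\to L^2}\geq e^{c\lambda_k}.
\]
\item[(iii)] There is $c>0$ such that, for all large $k$, some resonance $\zeta_k$ satisfies $|\zeta_k-\lambda_k|\leq e^{-c\lambda_k}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By \eqref{E:burq}, the growth in (ii) is the largest possible, up to the value of $c$. The linearized Poincar\'e map of $\gamma$ is the identity, so the instability is a nonlinear effect. The estimate \eqref{E:escape} is of the same kind as for an unstable geodesic of finite order on a surface of revolution, where the cutoff resolvent decays. Hence a polynomial rate of classical escape gives no improvement of \eqref{E:burq} in general.
\end{remark}

The wave and Schr\"odinger equations for this metric behave as they do under stable trapping.

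\begin{corollary}\label{C:evolution}
Let $g$ and $\chi$ be as in Theorem \ref{T:main}, and let $B$ be an open ball containing $\gamma$.
\begin{enumerate}
\item[(i)] For each integer $j\geq1$ there is $c_j>0$ such that, for every $t\geq0$, some nonzero solution of $(\pa_t^2-\Delta_g)u=0$ with data $u_0,u_1\in C_c^\infty(B)$ satisfies
\[
\int_B\big(|\pa_tu(t)|^2+|\nabla u(t)|^2\big)\geq
\frac{c_j}{\log^{2j}(2+t)}\big(\|u_0\|_{H^{j+1}}^2+\|u_1\|_{H^j}^2\big).
\]
\item[(ii)] For all $s,T>0$, the map $\chi e^{it\Delta_g}$ fails to be bounded from $L^2$ to $L^2([0,T];H^s)$.
\end{enumerate}
\end{corollary}

The rate in (i) is that of the upper bound in \cite{Bu98}.

Our starting point is the sphere
\[
\Sp^n=\{(z,x)\in\CC\times\RR^{n-1}:|z|^2+|x|^2=1\},
\]
with its great circle $\gamma=\{x=0\}$ and its highest weight harmonics $z^k$. We deform the round metric so that $\gamma$ becomes unstable while every $z^k$ remains an exact eigenfunction. This has a consequence for damped waves.

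\begin{theorem}\label{T:sphere}
Let $n\geq4$. Arbitrarily close to the round metric in $C^\infty$ there is a metric $g$ on $\Sp^n$ for which $\gamma$ is a geodesic and
\begin{equation}\label{E:eigen}
-\Delta_gz^k=k(k+n-1)z^k,\qquad k=0,1,2,\dots,
\end{equation}
and which admits a smooth damping $a\geq0$ with the following properties. Every geodesic other than $\gamma$ meets $\{a>0\}$. Yet there is $c>0$ such that, for every $t\geq0$, some nonzero solution of $(\pa_t^2-\Delta_g+a\pa_t)u=0$ with data $(u_0,u_1)$ satisfies
\[
\|\pa_tu(t)\|_{L^2}^2+\|\nabla u(t)\|_{L^2}^2\geq
\frac{c}{\log^2(2+t)}\big(\|u_0\|_{H^2}^2+\|u_1\|_{H^1}^2\big).
\]
\end{theorem}

So the logarithmic rate valid for arbitrary damping \cite{Le,Bu98} cannot be improved, even when geometric control fails along just one geodesic.

In three dimensions we obtain exponential growth if a potential is allowed, and any subexponential growth if it is not.

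\begin{theorem}\label{T:three}
Let $n=3$.
\begin{enumerate}
\item[(a)] There are $g$ and $\gamma$ as in Theorem \ref{T:main}, satisfying \textup{(i)}, and a real $V\in C_c^\infty(\RR^3)$, such that \textup{(ii)} and \textup{(iii)} hold for $-\Delta_g+V$.
\item[(b)] Let $\omega_k>0$ be any sequence tending to $0$. There is a smooth metric on $\RR^3$, Euclidean outside a compact set, whose only trapped geodesic is a simple closed geodesic $\gamma$, and such that
\[
\|\chi R(\lambda_k)\chi\|_{L^2\to L^2}\geq e^{\omega_k\lambda_k}
\]
for all large $k$, whenever $\chi\in C_c^\infty(\RR^3)$ equals $1$ near $\gamma$.
\end{enumerate}
\end{theorem}

\begin{remark}
The metric in (b) is infinitely degenerate at $\gamma$, and \eqref{E:escape} is not claimed for it. We do not know whether the potential in (a) can be removed. Our method says nothing about surfaces.
\end{remark}

\section{Expanding vector fields}

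\subsection{Escape of geodesics}
On Euclidean space the vector field $X=y\cdot\pa_y$ satisfies $\Lie_Xg=2g$, where $\Lie$ is the Lie derivative. For any metric and any vector field $X$, a geodesic $y(t)$ satisfies
\begin{equation}\label{E:virial}
\frac{d}{dt}\,g(X,\dot y)=\frac12(\Lie_Xg)(\dot y,\dot y).
\end{equation}
Positivity of $\Lie_Xg$ therefore excludes trapping. This is the geometric side of the multiplier method of Morawetz--Ralston--Strauss \cite{MRS}. We need the case in which positivity fails along one closed geodesic.

\begin{lemma}\label{L:escape}
Let $\gamma$ be a simple closed geodesic in a Riemannian manifold $(Y,g)$, and let $K_\gamma$ be the set of its unit tangent vectors. Let $X$ be a vector field on $Y$ which is orthogonal to $\gamma$, and suppose $\Lie_Xg$ is positive definite on $Y\setminus\gamma$. Then $\gamma$ is the only geodesic which stays in a compact set for all $t\in\RR$.

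Suppose in addition that $\Lie_Xg\geq c\dist(\cdot,\gamma)^Ng$ near $\gamma$. If the geodesic with initial unit vector $\rho$ stays in a compact set $B$ for $|t|\leq T$, then
\[
\dist(\rho,K_\gamma)\leq C_BT^{-1/(N+1)^2}.
\]
\end{lemma}

\begin{proof}
We consider unit speed geodesics $y(t)$ while they remain in a fixed compact set $B$. Put
\[
G(t)=g(X,\dot y(t)),\qquad \delta(t)=\dist(\dot y(t),K_\gamma).
\]
By \eqref{E:virial}, $G$ is nondecreasing. Since $X\perp\gamma$, we have $|G|\leq C\delta$. We claim that
\begin{equation}\label{E:observe}
\delta(t)\leq C\max_{t\leq t'\leq t+1}\dist(y(t'),\gamma).
\end{equation}
We may take $t=0$. If $\delta(0)$ is bounded below, \eqref{E:observe} follows by compactness, since the right side vanishes only when $\delta(0)=0$. If $\delta(0)$ is small, use local coordinates $(\theta,x)$ with $\gamma=\{x=0\}$. Then $\delta$ is comparable to $|x|+|\dot x|$, and $\ddot x=O(|x|+|\dot x|)$ because $\gamma$ is a geodesic. Hence
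\[
x(t')=x(0)+t'\dot x(0)+O(t'^2\delta(0)).
\]
Taking a small fixed $t'>0$ proves \eqref{E:observe}.

Suppose $y(t)\in B$ for all $t$. Each time $y$ is at distance at least $\eta>0$ from $\gamma$, the function $G$ gains a definite amount over the next unit of time. As $G$ is bounded, $\dist(y(t),\gamma)\to0$ as $t\to\pm\infty$. By \eqref{E:observe}, $G(t)\to0$ as $t\to\pm\infty$. Thus $G\equiv0$, and \eqref{E:virial} shows that $y$ lies in $\gamma$.

Under the additional hypothesis, \eqref{E:virial}, \eqref{E:observe} and the Lipschitz continuity of the distance give
\[
G(t+1)-G(t)\geq c\,\delta(t)^{N+1}.
\]
Reversing time if necessary, we may assume $G(0)\geq0$. We may also assume $T\geq3$. For $1\leq t\leq T$ we then have
\[
\delta(t)\geq cG(t)\geq cG(1)\geq c'\delta(0)^{N+1}.
\]
Summing over integer times, we obtain $C\geq G(T)\geq c(T-2)\delta(0)^{(N+1)^2}$.
\end{proof}

\subsection{The round sphere}\label{SS:round}
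Here $n\geq3$. Set $d=n-1$. On $\Sp^n\cap\{z\neq0\}$ we use the coordinates $\theta=\arg z$ and $x\in\RR^d$, with dual variables $(\sigma,\xi)$. We write
\[
r=|x|<1,\qquad q=\frac{r^2}{1-r^2}.
\]
The round metric $g_0$ has volume element $d\theta\,dx$ and dual quadratic form
\[
p_0=(1+q)\sigma^2+|\xi|^2-(x\cdot\xi)^2.
\]
We have $z=e^\psi$, where
\[
\psi=i\theta+\tfrac12\log(1-r^2),\qquad d\psi=i\,d\theta-(1+q)\,x\cdot dx.
\]
Let $g$ be any metric, and let $p$ be its dual quadratic form, extended complex bilinearly. Then $\Delta_gz^k=(k^2p(d\psi)+k\Delta_g\psi)z^k$. Hence \eqref{E:eigen} follows from the two equations
\begin{equation}\label{E:two}
p(d\psi)=-1,\qquad\Delta_g\psi=-d.
\end{equation}
Equations of this form define the complex-valued eigenfunctions of Gudmundsson--Sakovich \cite{GS}; see also \cite[Proposition 2.1]{Ki}. We shall keep $\psi$ fixed and regard \eqref{E:two} as an underdetermined system for the metric.

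Write $z=z_1+iz_2$. The vector field
\[
X=z_1\pa_{x_1}-x_1\pa_{z_1}+z_2\pa_{x_2}-x_2\pa_{z_2}
\]
generates rotations, so $\Lie_Xg_0=0$. Let $\Rot_\theta$ be the rotation of $\RR^d$ by the angle $\theta$ in the first two coordinates, and put $J(\theta)=\Rot_\theta e_1$. With a prime denoting $\pa_\theta$, we have
\begin{equation}\label{E:X}
X=\sqrt{1-r^2}\;J\cdot\pa_x-\frac{J'\cdot x}{\sqrt{1-r^2}}\,\pa_\theta.
\end{equation}
In particular $X$ is a unit normal field along $\gamma$.

The next proposition is the heart of the paper.

\begin{proposition}\label{P:deform}
Let $n\geq4$. Arbitrarily close to $g_0$ in $C^\infty$ there is a metric $g$ on $\Sp^n$, real analytic near $\gamma$, such that $g-g_0=O(r^2)$, the equations \eqref{E:eigen} hold, and
\begin{equation}\label{E:expand}
\Lie_Xg\geq c\,r^Ng\quad\text{on }\{r<r_0\}
\end{equation}
for some $c,r_0,N>0$.
\end{proposition}

Since $g-g_0=O(r^2)$, the circle $\gamma$ is a geodesic of $g$, and $X$ is still orthogonal to it.

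\begin{remark}
One might expect \eqref{E:expand} to rule out good quasimodes. Indeed, for $u\in C_c^\infty$ the usual commutator identity reads
\begin{multline*}
\operatorname{Re}\big\langle(-\Delta_g-\lambda^2)u,(2X+\dv_gX)u\big\rangle\\
=\int(\Lie_Xg)(\nabla u,\nabla\bar u)-\frac12\int(\Delta_g\dv_gX)\,|u|^2,
\end{multline*}
and the last term is formally of lower order. In our example, however, the component of $\Lie_Xg$ along $\gamma$ is of size $r^N$, while $\Delta_g\dv_gX$ is of size $r^{N-4}$. On a beam of width $\lambda^{-1/2}$ the two integrals have the same order, and for $u=z^k$ they cancel.
\end{remark}

\subsection{Proof of Proposition \ref{P:deform}}

The proof has four steps. If $\mu\,d\theta\,dx$ is the volume element of $g$, then \eqref{E:two} is linear in the pair $(\mu p,\mu)$. We first write down a family of solutions of this linear system which contains a free function. We then choose that function so that $\mu$ really is the volume density. Next we find the leading part of $p-p_0$ at $\gamma$, which is a sum of odd powers of linear functions multiplied by definite forms. Finally, we differentiate along $X$. When the power is high, the terms in which the derivative falls on the linear functions dominate, and these have a sign.

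\medskip
\noindent{\bf Step 1: The linear equations.}

Choose a basis $w_1,\dots,w_d$ of $\RR^d$ consisting of unit vectors such that
\begin{equation}\label{E:basis}
w_j\cdot e_1>0,\qquad
\big((w_j\cdot e_1)^2+(w_j\cdot e_2)^2\big)^{1/2}<\frac1{2(d-1)}.
\end{equation}
This is possible because, for $d\geq3$, these conditions define a nonempty open subset of the unit sphere. Put
\[
v_j=\Rot_\theta w_j,\qquad \ell_j=v_j\cdot x,\qquad
\Omega_j=(v_j\cdot x)\,v_j'-(v_j'\cdot x)\,v_j.
\]
For fixed $\theta$, the field $\Omega_j$ is an infinitesimal rotation of $\RR^d$. As $|v_j|=1$ and $v_j\cdot v_j'=0$, we have
\begin{equation}\label{E:Omega}
\Omega_j\cdot x=0,\quad \dv_x\Omega_j=0,\quad
(\pa_\theta+\Omega_j\cdot\pa_x)\ell_j=0,\quad|\Omega_j|\leq|v_j'|\,r.
\end{equation}
Also $v_j\cdot J=w_j\cdot e_1>0$, and $|v_j'|<1/(2(d-1))$ by \eqref{E:basis}.

Let $m\geq d$ be an odd integer, to be fixed in Step 4, and let $\ep>0$ be small depending on $m$. Let $\eta\in C_c^\infty((-1,1))$ equal $1$ near $0$. Define
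\[
M=\ep\,\eta(r)\sum_j\ell_j^m,\qquad
\nu=\frac1d\dv_x(qMx),\qquad P=\nu+q^2M,\qquad\mu=1+\nu.
\]
By homogeneity of $\ell_j^m$, we have $\nu=\ep\beta(r)\sum_j\ell_j^m$, where
\begin{equation}\label{E:beta}
\beta=\frac{(m+d)q\eta+r\pa_r(q\eta)}{d}=b\,r^2+O(r^4),\qquad
b=\frac{m+d+2}{d}\geq2.
\end{equation}
Near $r=0$, the function $\beta$ is analytic in $r^2$. Now set
\[
W=\ep\,(\beta+q^2\eta)\sum_j\ell_j^m\,\Omega_j.
\]
Since $P=\ep(\beta+q^2\eta)\sum_j\ell_j^m$, it follows from \eqref{E:Omega} that
\begin{equation}\label{E:flux}
W\cdot x=0,\qquad\pa_\theta P+\dv_xW=0.
\end{equation}

Write $\Pi=r^2|\xi|^2-(x\cdot\xi)^2$. For a smooth real function $f(\theta,x)$, consider the quadratic form
\begin{equation}\label{E:F}
F=p_0+P\sigma^2+M(x\cdot\xi)^2+2\sigma\,W\cdot\xi+f\,\Pi.
\end{equation}
We identify $F$ with its symmetric matrix. The matrix of $\Pi$ annihilates $d\psi$. Hence, whatever $f$ is,
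\[
F\,d\psi=i(1+q+P)\,\pa_\theta+\big(iW-(1+qM)x\big)\cdot\pa_x.
\]
We pair this vector field with $d\psi$, and we also take its divergence with respect to $d\theta\,dx$. Using \eqref{E:flux}, we find
\begin{equation}\label{E:linear}
\begin{aligned}
F(d\psi)&=-(1+q+P)+q(1+qM)=-\mu,\\
\dv(F\,d\psi)&=i(\pa_\theta P+\dv_xW)-d-\dv_x(qMx)=-d\cdot\mu.
\end{aligned}
\end{equation}

\medskip
\noindent{\bf Step 2: The volume density.}

We define $g$ by $p=F/\mu$. Its volume element is $\mu\,d\theta\,dx$ exactly when $\det F=\mu^{d-1}$. In that case $\Delta_gu=\mu^{-1}\dv(F\,du)$, so that \eqref{E:linear} becomes \eqref{E:two}.

For $r>0$, split $\xi$ into its radial component $\xi_r$ and its part $\xi_\perp$ orthogonal to $x$. With $\tau=1+r^2f$, we have
\[
F=(1+q+P)\sigma^2+(1-r^2)(1+qM)\xi_r^2+\tau|\xi_\perp|^2+2\sigma\,W\cdot\xi_\perp.
\]
The condition $\det F=\mu^{d-1}$ is therefore
\begin{equation}\label{E:det}
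(1+\alpha_1)\,\tau^{d-2}\big((1+\alpha_2)\tau-\alpha_4\big)=(1+\alpha_3)^{d-1},
\end{equation}
where
\[
\alpha=\big(qM,\ (1-r^2)P,\ \nu,\ (1-r^2)|W|^2\big).
\]
By the implicit function theorem, \eqref{E:det} has a solution which is analytic in $\alpha$ near $0\in\RR^4$, with
\[
\tau=1+\alpha_3-\frac{\alpha_1+\alpha_2-\alpha_4}{d-1}+O(|\alpha|^2).
\]
For small $\ep$ this defines $\tau$ on all of $\{r<1\}$. Write $\tau-1=\sum_i\alpha_i\tau_i(\alpha)$ with $\tau_i$ analytic. Each $\alpha_i$ is $r^2$ times a smooth function which is analytic near $\gamma$, compactly supported in $\{r<1\}$, and $O(\ep)$ in $C^\infty$. Hence $f=(\tau-1)/r^2$ is smooth and has these three properties. By \eqref{E:beta},
\begin{equation}\label{E:f}
f=\Big(b-\frac{b+1}{d-1}\Big)M+O(r^{m+2}).
\end{equation}

Thus, for small $\ep$, $g$ is a Riemannian metric which equals $g_0$ for $r$ near $1$. It extends smoothly to $\Sp^n$, is analytic near $\gamma$, and tends to $g_0$ in $C^\infty$ as $\ep\to0$. It satisfies \eqref{E:eigen} where $z\neq0$, and hence everywhere by continuity.

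\medskip
\noindent{\bf Step 3: The leading term at $\gamma$.}

We give $x$ and $\xi$ weight $1$, and $\theta$ and $\sigma$ weight $0$. Let $\cS_l$ be the space of quadratic forms $A_0\sigma^2+\sigma A_1\cdot\xi+A_2\xi\cdot\xi$ whose coefficients are smooth near $\gamma$ and satisfy $A_i=O(r^{l-i})$. Every element of $\cS_l$ is $O(r^{l-2}E)$, where
\[
E=r^2\sigma^2+|\xi|^2.
\]
From \eqref{E:F} and $P=\nu+q^2M$ we get
\[
\mu(p-p_0)=(q^2M-q\nu)\sigma^2+(M+\nu)(x\cdot\xi)^2-\nu|\xi|^2+2\sigma\,W\cdot\xi+f\,\Pi.
\]
Insert $\nu=b\,r^2M+O(r^{m+4})$, the expansion \eqref{E:f}, and the identity $r^2|\xi|^2=\Pi+(x\cdot\xi)^2$. The result is
\begin{equation}\label{E:leading}
p-p_0=-\ep b\sum_j\ell_j^m\,Q_j\mod\cS_{m+6},
\end{equation}
where
\begin{equation}\label{E:Q}
Q_j=(1-b^{-1})\big(r^4\sigma^2+(x\cdot\xi)^2\big)+\frac{1+b^{-1}}{d-1}\,\Pi-2r^2\sigma\,\Omega_j\cdot\xi\ \in\cS_4.
\end{equation}
In particular $g-g_0=O(r^{m+2})$.

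As $b\geq2$ and $d\geq3$, the first two terms of \eqref{E:Q} add up to at least $r^2E/(d-1)$. By \eqref{E:Omega}, the last term is at most $|v_j'|\,r^2E$ in absolute value. Our choice \eqref{E:basis} therefore gives
\begin{equation}\label{E:Qpos}
Q_j\geq c_0\,r^2E,\qquad c_0=\frac1{2(d-1)}.
\end{equation}
Note that $c_0$ does not depend on $m$.

\medskip
\noindent{\bf Step 4: Positivity.}

Let $\ham$ be the Hamilton vector field of
\[
\sqrt{1-r^2}\;J\cdot\xi-\frac{J'\cdot x}{\sqrt{1-r^2}}\,\sigma,
\]
that is, the lift of \eqref{E:X} to the cotangent bundle. If $g$ is used to identify vectors with covectors, the quadratic form of $\Lie_Xg$ is $-\ham p$. Since $\Lie_Xg_0=0$, we have $\ham p_0=0$. Differentiating the Hamiltonian, we find
\[
\ham=D+O(r)\pa_\theta+O(r^2)\pa_x+\big(O(1)\xi+O(r)\sigma\big)\pa_\sigma+\big(O(r)\xi+O(r^2)\sigma\big)\pa_\xi,
\]
where the coefficients are smooth in $(\theta,x)$ and
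\[
D=J\cdot\pa_x+\sigma J'\cdot\pa_\xi.
\]
Thus $D$ maps $\cS_l$ to $\cS_{l-1}$, and $\ham-D$ maps $\cS_l$ to $\cS_{l+1}$. Since $D\ell_j=w_j\cdot e_1$, equation \eqref{E:leading} gives
\begin{equation}\label{E:Hp}
-\ham p=\ep b\sum_j\ell_j^{m-1}\big(m\,(w_j\cdot e_1)\,Q_j+\ell_j\,DQ_j\big)\mod\cS_{m+5}.
\end{equation}

The polynomials $Q_j$ depend on $m$ only through $b^{-1}\in(0,1/2]$. Hence $|DQ_j|\leq C_0\,rE$ with $C_0$ independent of $m$. We now fix an odd $m\geq d$ so large that
\[
m\,(w_j\cdot e_1)\,c_0\geq C_0+1\quad\text{for all }j,
\]
and then fix $\ep$. Since $m-1$ is even and $|\ell_j|\leq r$, it follows from \eqref{E:Qpos} and \eqref{E:Hp} that
\[
-\ham p\geq\ep b\,r^2E\sum_j\ell_j^{m-1}-Cr^{m+3}E.
\]
The $w_j$ form a basis, so $\sum_j\ell_j^{m-1}\geq c\,r^{m-1}$. For small $r$ we conclude that
\[
-\ham p\geq c\,r^{m+1}E\geq c'\,r^{m+3}p.
\]
This is \eqref{E:expand} with $N=m+3$. \qed

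\section{Extension to Euclidean space}

We now transplant a neighbourhood of $\gamma$ to $\RR^n$ without creating any other trapped geodesic. The idea of prescribing the bounded geodesics by letting a convexity condition degenerate appears, for a foliation by spheres, in Bangert--R\"ottgen \cite{BR}. We use a vector field which need not be a gradient.

\begin{lemma}\label{L:extend}
Let $n\geq3$, and let $\gamma$ and $X$ be as in \S\ref{SS:round}. Let $g$ be a smooth metric near $\gamma$ such that $\Lie_Xg$ is positive definite off $\gamma$. Then there are a smooth metric $\tilde g$ on $\RR^n$, Euclidean outside a compact set, and a real analytic isometric embedding of a neighbourhood of $\gamma$ into $(\RR^n,\tilde g)$, with the following properties. The embedding takes $X$ to $y\cdot\pa_y$, and $\Lie_{y\cdot\pa_y}\tilde g$ is positive definite off the image of $\gamma$.
\end{lemma}

\begin{proof}
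The hypersurface $\{J(\theta)\cdot x=0\}$ contains $\gamma$ and is parametrized by $x=\Rot_\theta(0,w)$, with $w\in\RR^{n-2}$. By \eqref{E:X}, $X$ is transverse to it along $\gamma$. Flowing along $X$ for time $s$, we get analytic coordinates $(s,\theta,w)$ on a neighbourhood of $\gamma$, in which $X=\pa_s$. Write $U_\delta=\{|s|<\delta,\ |w|<\delta\}$, and fix $\delta>0$ so small that these coordinates and $g$ are defined on $U_{4\delta}$. We embed $U_{4\delta}$ in $\RR^n=\CC\times\RR^{n-2}$ by
\[
y=e^s\big(\sqrt{1-|w|^2}\,e^{i\theta},\,w\big).
\]
Then $X$ becomes $y\cdot\pa_y$, which we continue to call $X$ on all of $\RR^n$.

Choose a metric $g_1$ on $\RR^n$ which equals $g$ near $\overline{U_{2\delta}}$ and is Euclidean outside $U_{3\delta}$. The form $\Lie_Xg_1$ is positive definite, except on $\gamma$ and possibly on the compact set $L=\overline{U_{3\delta}}\setminus U_{2\delta}$.

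We use polar coordinates $y=e^s\omega$. Choose $h\in C_c^\infty(\RR\times\Sp^{n-1})$ with $h\geq0$ everywhere, $h\geq1$ on $L$, and $h=0$ on $U_\delta$. We can arrange that the two integrals
\[
I_\pm(\omega)=\int_{\pm s>0}h(s,\omega)\,ds
\]
do not depend on $\omega$. To do so, add to $h$ the functions $(\max I_\pm-I_\pm(\omega))h_\pm(s)$, where $h_\pm\geq0$ is smooth, is compactly supported in $\{\pm s>\delta\}$, and has integral $1$. For $\Lambda>0$, put
\[
\varphi(s,\omega)=\Lambda\int_0^sh(s',\omega)\,ds'.
\]
Then $\varphi$ vanishes on $U_\delta$, and it is constant near $y=0$ and near infinity. Moreover
\[
\Lie_X(e^{2\varphi}g_1)=e^{2\varphi}\big(2\Lambda h\,g_1+\Lie_Xg_1\big),
\]
which is positive definite off $\gamma$ when $\Lambda$ is large. Near infinity, $e^{2\varphi}g_1$ is a constant multiple of the Euclidean metric. A dilation of $\RR^n$ removes this constant and preserves $X$.
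\end{proof}

\section{Quasimodes and resonances}\label{S:quasi}

\subsection{Proof of Theorem \ref{T:main}}\label{SS:main}
Apply Lemma \ref{L:extend} to the metric of Proposition \ref{P:deform}, and call the resulting metric $g$. Part (i) follows from Lemma \ref{L:escape}, applied on $\RR^n$ with $X=y\cdot\pa_y$, together with \eqref{E:expand}.

The function $z$ is defined near $\gamma\subset\RR^n$ and satisfies \eqref{E:eigen} there. Let $\chi_0\in C_c^\infty(\RR^n)$ equal $1$ near $\gamma$, with support so close to $\gamma$ that \eqref{E:eigen} holds and $\chi=1$ on it. Set
\[
\phi_k=\frac{\chi_0z^k}{\|\chi_0z^k\|_{L^2}},\qquad f_k=(-\Delta_g-\lambda_k^2)\phi_k.
\]
Since $|z|^2=1-r^2$, we have $\|\chi_0z^k\|_{L^2}\geq ck^{-d/4}$. On the other hand,
\[
(-\Delta_g-\lambda_k^2)\chi_0z^k=-[\Delta_g,\chi_0]z^k
\]
is supported in a set where $|z|\leq1-c$. Hence, for large $k$,
\begin{equation}\label{E:quasi}
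\|\phi_k\|_{L^2}=1,\qquad\|f_k\|_{L^2}\leq e^{-c\lambda_k}.
\end{equation}
For $\phi\in C_c^\infty$, the identity $R(\lambda)(-\Delta_g-\lambda^2)\phi=\phi$ holds when $\operatorname{Im}\lambda>0$, and by continuation when $\lambda>0$. Therefore $\phi_k=\chi R(\lambda_k)\chi f_k$, and (ii) follows from \eqref{E:quasi}.

For (iii) we use the theorem of Tang--Zworski \cite{TZ}, in the form given by Stefanov \cite[\S5]{St}; see also \cite[\S7.3]{DZ}. It concerns a self-adjoint black box perturbation $P(h)$ of $-h^2\Delta$, with $h$ tending to $0$ along a sequence. Suppose there are normalized functions $u(h)$, supported in a fixed compact set, with $\|(P(h)-1)u(h)\|\leq e^{-c/h}$. Then, for some $c'>0$ and all small $h$, the operator $P(h)$ has a resonance within distance $e^{-c'/h}$ of $1$. By \eqref{E:quasi}, this applies to $P(h)=-h^2\Delta_g$ with $h=1/\lambda_k$. Undoing the scaling gives (iii). \qed

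\subsection{Sharpness of logarithmic decay}

\begin{proof}[Proof of Corollary \ref{C:evolution}]
We may assume that $\chi_0$ is supported in $B$. On its support $|\pa^\alpha z^k|\leq C_\alpha k^{|\alpha|}|z|^k$, and so $\|\phi_k\|_{H^l}\leq C_lk^l$ for each integer $l\geq0$.

Let $u$ solve the wave equation with data $u_0=\phi_k/(i\lambda_k)$ and $u_1=\phi_k$. For $t,\lambda\geq0$ and $\lambda_k\geq1$ we have
\[
\Big|\cos t\lambda+\frac{i\lambda}{\lambda_k}\sin t\lambda-e^{it\lambda_k}\Big|\leq(1+t)\,|\lambda^2-\lambda_k^2|.
\]
The spectral theorem and \eqref{E:quasi} then give
\[
\|\pa_tu(t)-e^{it\lambda_k}\phi_k\|_{L^2}\leq(1+t)e^{-c\lambda_k}.
\]
Take $k=\lceil C_1\log(2+t)\rceil$ with $C_1$ large. Then $\|\pa_tu(t)\|_{L^2(B)}\geq1/2$, while the data have norm $O(k^j)$ in $H^{j+1}\times H^j$. This proves (i).

For (ii) we may assume $s\leq2$. From $\lambda_k^2\phi_k=-\Delta_g\phi_k-f_k$ we get $\|\phi_k\|_{H^{-2}}\leq C\lambda_k^{-2}$. By interpolation, $\|\phi_k\|_{H^{-s}}\leq C\lambda_k^{-s}$. By Duhamel's formula,
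\[
\|e^{it\Delta_g}\phi_k-e^{-it\lambda_k^2}\phi_k\|_{L^2}\leq Te^{-c\lambda_k},\qquad0\leq t\leq T.
\]
Thus $|\langle\chi e^{it\Delta_g}\phi_k,\phi_k\rangle|\geq1/2$ for large $k$. It follows that $\|\chi e^{it\Delta_g}\phi_k\|_{H^s}\geq c\lambda_k^s$ throughout $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:sphere}]
Let $g$ be the metric of Proposition \ref{P:deform}. Choose $a\geq0$ which vanishes for $r\leq r_0/4$ and is positive for $r\geq r_0/2$. A geodesic which misses $\{a>0\}$ stays in $\{r\leq r_0/2\}$. By Lemma \ref{L:escape}, applied on $Y=\{r<r_0\}$, it is $\gamma$.

Now let $\phi_k=z^k/\|z^k\|_{L^2}$, so that $\|a\phi_k\|_{L^2}\leq e^{-c\lambda_k}$ for large $k$. The function $v=e^{it\lambda_k}\phi_k/(i\lambda_k)$ solves the damped wave equation with right hand side $e^{it\lambda_k}a\phi_k$. Let $u$ be the exact solution with the same data. As $a\geq0$, the energy inequality gives $\|\pa_t(u-v)(t)\|_{L^2}\leq te^{-c\lambda_k}$. The data have norm $O(k)$ in $H^2\times H^1$. We conclude by taking $k=\lceil C_1\log(2+t)\rceil$ as before.
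\end{proof}

\section{Three dimensions}

We finish with the proof of Theorem \ref{T:three}. Now $d=2$, and the second condition in \eqref{E:basis} cannot be met, since $|v_j'|=1$.

\subsection{Exponential growth with a potential}
Let $w_1,w_2$ be independent unit vectors in $\RR^2$ with $w_j\cdot e_1>0$. Step 1 of the proof of Proposition \ref{P:deform} goes through, and gives \eqref{E:linear} for every $f$. In place of Step 2, we take
\[
f=-2bM
\]
and define $g$ by $p=F/\mu$. The computation of Step 3 gives \eqref{E:leading} with
\[
Q_j=(1-b^{-1})\big(r^4\sigma^2+(x\cdot\xi)^2\big)+3\Pi-2r^2\sigma\,\Omega_j\cdot\xi.
\]
In the plane $(\Omega_j\cdot\xi)^2=\Pi$. So the last term is at most $\frac25r^4\sigma^2+\frac52\Pi$ in absolute value, and \eqref{E:Qpos} holds with $c_0=1/10$. Step 4 is unchanged and yields \eqref{E:expand}. Lemmas \ref{L:extend} and \ref{L:escape} then give a metric on $\RR^3$, analytic near $\gamma$, which satisfies (i).

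Near $\gamma$, define a smooth function $A>0$ by $\mu\,d\theta\,dx=A^2\,d\mathrm{Vol}_g$. Then
\[
\mu^{-1}\dv(F\,du)=A^{-2}\dv_g(A^2\nabla u)=A^{-1}(\Delta_g-V)(Au),\qquad V=\frac{\Delta_gA}{A}.
\]
By \eqref{E:linear}, we have $(-\Delta_g+V-\lambda_k^2)(Az^k)=0$ near $\gamma$. Extend $V$ from a neighbourhood of $\gamma$ to a real function in $C_c^\infty(\RR^3)$. The argument of \S\ref{SS:main}, with $Az^k$ in place of $z^k$, proves (ii) and (iii) for $-\Delta_g+V$. This proves part (a).

\subsection{Subexponential growth without a potential}
We use the coordinates $(s,\theta,w)$ from the proof of Lemma \ref{L:extend}, on a small compact neighbourhood of $\gamma$ in $\Sp^3$. There $s^2+w^2$ is comparable to $r^2$. For $j\geq1$, let $h_j\in C^\infty(\RR)$ vanish on $(-\infty,j^{-2}]$ and be positive elsewhere. Put
\[
\varphi_j=\int_0^sh_j(s'^2+w^2)\,ds',\qquad
\varphi=\sum_j\ep_j\varphi_j,\qquad g=e^{2\varphi}g_0,
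\]
with $\ep_j>0$ to be chosen. The function $\varphi_j$ vanishes where $s^2+w^2\leq j^{-2}$. Hence
\[
(|\varphi_j|+|\nabla\varphi_j|)\,|z|^k\leq C_je^{-ck/j^2}.
\]
Set $N_k=\omega_k\lambda_k+\lambda_k^{1/2}$. Since $N_k=o(k)$, we may choose $\ep_j$ so small that
\[
\ep_jC_je^{-ck/j^2}\leq2^{-j}e^{-N_k}\quad\text{for all }k,
\]
and also so small that the series for $\varphi$ converges in $C^\infty$.

Then $\varphi$ vanishes to infinite order on $\gamma$, and $\Lie_Xg=2(X\varphi)g$ is positive definite off $\gamma$. By Lemmas \ref{L:extend} and \ref{L:escape}, a neighbourhood of $\gamma$ embeds isometrically in $\RR^3$, with a metric which is Euclidean outside a compact set and traps only $\gamma$.

Near $\gamma$ we have $\Delta_g=e^{-2\varphi}(\Delta_{g_0}+\nabla_{g_0}\varphi\cdot\nabla_{g_0})$, and therefore
\[
|(\Delta_g+\lambda_k^2)z^k|\leq Ck^2(|\varphi|+|\nabla\varphi|)\,|z|^k\leq Ck^2e^{-N_k}.
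\]
The functions $\phi_k$ of \S\ref{SS:main} thus satisfy
\[
\|(\Delta_g+\lambda_k^2)\phi_k\|_{L^2}\leq Ck^{5/2}\big(e^{-N_k}+e^{-ck}\big)\leq e^{-\omega_k\lambda_k}
\]
for large $k$. The lower bound on the resolvent follows as in \S\ref{SS:main}, and this proves part (b). \qed

\begin{thebibliography}{BCGLL11}

\bibitem[BR12]{BR}
V.~Bangert and N.~R\"ottgen, \emph{Isoperimetric inequalities for minimal submanifolds in Riemannian manifolds: a counterexample in higher codimension}, Calc. Var. Partial Differential Equations \textbf{45} (2012), 455--466.

\bibitem[BCGLL11]{BCGLL}
T.~Betcke, S.~N. Chandler-Wilde, I.~G. Graham, S.~Langdon, and M.~Lindner, \emph{Condition number estimates for combined potential integral operators in acoustics and their boundary element discretisation}, Numer. Methods Partial Differential Equations \textbf{27} (2011), 31--69.

\bibitem[BBR10]{BBR}
J.-F. Bony, N.~Burq, and T.~Ramond, \emph{Minoration de la r\'esolvante dans le cas captif}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 1279--1282.

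\bibitem[Bur98]{Bu98}
N.~Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math. \textbf{180} (1998), 1--29.

\bibitem[Bur04]{Bu04}
N.~Burq, \emph{Smoothing effect for Schr\"odinger boundary value problems}, Duke Math. J. \textbf{123} (2004), 403--427.

\bibitem[CP02]{CP}
F.~Cardoso and G.~Popov, \emph{Quasimodes with exponentially small errors associated with elliptic periodic rays}, Asymptot. Anal. \textbf{30} (2002), 217--247.

\bibitem[CV02]{CV}
F.~Cardoso and G.~Vodev, \emph{Uniform estimates of the resolvent of the Laplace--Beltrami operator on infinite volume Riemannian manifolds. II}, Ann. Henri Poincar\'e \textbf{3} (2002), 673--691.

\bibitem[CSGS20]{CSGS}
S.~N. Chandler-Wilde, E.~A. Spence, A.~Gibbs, and V.~P. Smyshlyaev, \emph{High-frequency bounds for the Helmholtz equation under parabolic trapping and applications in numerical analysis}, SIAM J. Math. Anal. \textbf{52} (2020), 845--893.

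\bibitem[Chr07]{Ch07}
H.~Christianson, \emph{Semiclassical non-concentration near hyperbolic orbits}, J. Funct. Anal. \textbf{246} (2007), 145--195.

\bibitem[Chr13]{Ch13}
H.~Christianson, \emph{High-frequency resolvent estimates on asymptotically Euclidean warped products}, arXiv:1303.6172.

\bibitem[DZ19]{DZ}
S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Graduate Studies in Mathematics 200, Amer. Math. Soc., 2019.

\bibitem[GS08]{GS}
S.~Gudmundsson and A.~Sakovich, \emph{Harmonic morphisms from the classical compact semisimple Lie groups}, Ann. Global Anal. Geom. \textbf{33} (2008), 343--356.

\bibitem[Ika88]{Ik}
M.~Ikawa, \emph{Decay of solutions of the wave equation in the exterior of several convex bodies}, Ann. Inst. Fourier \textbf{38} (1988), 113--146.

\bibitem[Kis24]{Ki}
A.~Kislitsyn, \emph{Minimal submanifolds in spheres and complex-valued eigenfunctions}, arXiv:2407.09708.

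\bibitem[Leb96]{Le}
G.~Lebeau, \emph{\'Equation des ondes amorties}, in Algebraic and geometric methods in mathematical physics, Math. Phys. Stud. 19, Kluwer, 1996, 73--109.

\bibitem[MRS77]{MRS}
C.~S. Morawetz, J.~V. Ralston, and W.~A. Strauss, \emph{Decay of solutions of the wave equation outside nontrapping obstacles}, Comm. Pure Appl. Math. \textbf{30} (1977), 447--508.

\bibitem[NZ09]{NZ}
S.~Nonnenmacher and M.~Zworski, \emph{Quantum decay rates in chaotic scattering}, Acta Math. \textbf{203} (2009), 149--233.

\bibitem[Ral71]{Ra}
J.~V. Ralston, \emph{Trapped rays in spherically symmetric media and poles of the scattering matrix}, Comm. Pure Appl. Math. \textbf{24} (1971), 571--582.

\bibitem[Ste05]{St}
P.~Stefanov, \emph{Approximating resonances with the complex absorbing potential method}, Comm. Partial Differential Equations \textbf{30} (2005), 1843--1862.

\bibitem[TZ98]{TZ}
S.-H. Tang and M.~Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. \textbf{5} (1998), 261--272.

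\bibitem[Wun12]{Wu}
J.~Wunsch, \emph{Resolvent estimates with mild trapping}, Journ\'ees \'Equations aux d\'eriv\'ees partielles (2012), Expos\'e XIII.

\bibitem[WZ11]{WZ}
J.~Wunsch and M.~Zworski, \emph{Resolvent estimates for normally hyperbolic trapped sets}, Ann. Henri Poincar\'e \textbf{12} (2011), 1349--1385.

\end{thebibliography}

\end{document}
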